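\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathcal F}
\newcommand{\Rg}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Ex}{\mathbb E}
\newcommand{\pf}[2]{\langle #1\mid #2\rangle}
\newcommand{\collapse}{\mathrm{NP}\subseteq\mathrm{P/poly}}

\title{On the Hardness of Incentive-Compatible Welfare Maximization\\ in Natural Single-Parameter Settings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether incentive compatibility limits polynomial-time welfare maximization in any natural single-parameter problem. We study public projects in which each player's valuation is a private number times a public nonnegative additive function. For deterministic mechanisms, we show that the answer is yes.
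\begin{itemize}
\item We prove a computational analogue of Roberts' theorem. Take any packing problem with known project costs, and add four projects that can only be built alone. Every incentive-compatible $\alpha$-approximation for single-parameter players yields an affine maximizer with ratio $\alpha$ for arbitrary nonnegative weights, up to an exponentially small additive error.
\item We deduce an essentially tight separation for scheduling split intervals. If each project occupies $d$ intervals out of $q$ time slots, there is a $2d$-approximation algorithm. Yet for every $\varepsilon>0$ there is a constant $d$ for which no polynomial-time incentive-compatible mechanism has ratio $q^{1-\varepsilon}$, unless $\collapse$. Building the best single project has ratio $q$.
\item A gap remains when there are no costs. For choosing a site and a $d$-set packing at that site, the greedy algorithm has ratio $d$, whereas mechanisms need ratio $2^{\Omega(\sqrt d)}$ under the same assumption.
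\end{itemize}
\end{abstract}

\section{Introduction}

Much of Algorithmic Mechanism Design is organized around one contrast. When valuations are unrestricted, Roberts' theorem \cite{Rob} says that only affine maximizers are incentive-compatible. An affine maximizer solves an optimization problem exactly, and so characterizations of this kind lead to computational hardness \cite{PSS}. When each player has one private parameter, monotonicity suffices \cite{Mye,AT}. Monotone algorithms match the best possible algorithms for single-minded auctions \cite{LOS}, knapsack \cite{BKV}, related machines \cite{CK}, and all single-crossing multi-unit auctions \cite{BDR}.

Is this always so? Roughgarden \cite[Lecture 4]{Rou} asks whether some \emph{natural} single-parameter problem separates monotone polynomial-time algorithms from general ones. The closest result is due to Babaioff, Dobzinski and Ron \cite{BDR}, who obtain a separation for an objective function designed for that purpose. Their main open question is whether any single-crossing domain gives a separation for welfare.

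A related line of work, initiated by Chawla, Immorlica and Lucier \cite{CIL}, rules out black-box transformations of algorithms into mechanisms \cite{PS,GLT,BHL}. There, the difficulty is to extract information from an algorithm that is given as an oracle. We are interested in explicit problems, where the algorithm is a standard one and the mechanism sees everything that the algorithm sees.

\subsubsection*{Public Projects with Linear Players}

We consider the public project setting of Clarke \cite{Cla}, with many projects and a constraint on which of them can be built together. Each project has a known cost. Each player $i$ has a known usage $a_i(e)\ge 0$ of every project $e$, and a private value $t_i\ge0$ per unit of usage. The welfare is the total value minus the total cost. These are the linear domains of \cite{Mye,AT}, so they are single crossing. The cost can be viewed as one more player, whose domain consists of a single valuation.

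Without incentives, there is nothing new in such a problem: compute the net weight of each project, discard those of negative weight, and run an algorithm for the underlying packing problem. Mechanisms in this paper are deterministic, and approximation ratios are at least $1$.

\subsection*{Our Results}
\subsubsection*{Single-Parameter Mechanisms Compute Affine Maximizers}

Our first result shows that the contrast described above can disappear. Call a project \emph{exclusive} if it cannot be built together with any other project, for example because it exhausts some resource.

\medskip\noindent\textbf{Theorem (informal):} Add four exclusive projects to any packing problem. Given an incentive-compatible $\alpha$-approximation for linear players, polynomially many calls to it compute an affine maximizer with ratio $\alpha$ for the original problem with arbitrary nonnegative weights, up to an exponentially small additive error.
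\medskip

Proofs of Roberts' theorem let one player change his values for many alternatives independently. Our players cannot do that, and a change in one type may change the outcome for all other players. Instead, we use the exclusive projects to measure the mechanism. Let $W(w)$ be the largest weight that an exclusive project can have and still lose, when the other projects have weights $w$. We first show that any finite ratio forces accurate comparisons \emph{among} the exclusive projects. We then place them just below and just above each player's values for winning and for losing. This determines the partial derivatives of $W$: they form the incidence vector of a feasible set. Finally, we show that $W$ is nearly convex, and hence is nearly the value of an affine maximizer. Comparing an algorithm with an outside option also underlies the bitonic algorithms of Mu'alem and Nisan \cite{MN}, where it is used to design mechanisms.

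\subsubsection*{A Tight Separation for a Classical Problem}

In \emph{$d$-interval scheduling} there are $q$ time slots. Each project occupies a nonempty union of at most $d$ intervals, and the chosen projects must not overlap. Bar-Yehuda et al.\ \cite{BHNSS} give a polynomial-time $2d$-approximation. Building the best single project, or none, is an incentive-compatible $q$-approximation.

\medskip\noindent\textbf{Theorem:} Unless $\collapse$, for every $\varepsilon>0$ there is a constant $d$ such that no polynomial-time incentive-compatible mechanism for $d$-interval scheduling with linear players has ratio $q^{1-\varepsilon}$. Already for $d=3$, no such mechanism has ratio $q^{1/50}$.
\medskip

To the best of our knowledge, this is the first separation for a natural single-parameter problem. As in Papadimitriou, Schapira and Singer \cite{PSS}, we find a hard problem inside the range of the affine maximizer. Their shattering argument does not suffice here, because a set shattered by packings is itself a packing and thus contains no conflicts. We use hypergraph containers to find a hard instance \emph{all of whose packings} are in the range.

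We also give a short direct proof that knapsack with linear players and costs has no incentive-compatible FPTAS unless $\mathrm P=\mathrm{NP}$. Thus the schemes of \cite{BKV,BDR} do not extend to public projects.

\subsubsection*{A Separation without Costs}

The results above use instances in which the costs cancel most of the value. Our last result, proved by a different method, shows that this cancellation is not needed for a separation. In \emph{$d$-packing with a choice of site} we choose one of several sites and build some of the projects available there. Each project needs at most $d$ resources, and resources cannot be shared. Players may value the site as well as the projects. Running the greedy algorithm at every site gives ratio $d$.

\medskip\noindent\textbf{Theorem:} Unless $\collapse$, polynomial-time incentive-compatible mechanisms for $d$-packing with a choice of site have ratio $2^{\Omega(\sqrt d)}$, even with no costs and with types in $\{0,1\}$.
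\medskip

In particular, the question of \cite{BDR} has a positive answer even if all values must be nonnegative.

\subsection*{Open Questions}

Is there a constant-factor mechanism for $3$-interval scheduling when there are no costs? Our players care about outcomes in which their own project is not built; is there a natural separation in an auction without externalities? Finally, our proofs do not apply to randomized mechanisms, and it would be interesting to find a natural problem that is hard for them too.

\subsubsection*{Structure of the Paper}

Section \ref{sec-basics} has the definitions and the knapsack result. Section \ref{sec-affine} constructs the affine maximizer, and Section \ref{sec-intervals} applies it to interval scheduling. Section \ref{sec-nocost}, which can be read independently of these two, treats the case without costs.

\section{Linear Public Projects: The Basics}\label{sec-basics}

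The alternatives are the feasible subsets of a finite set of projects. For a vector $a$ indexed by projects, write $a(S)=\sum_{e\in S}a(e)$, and let $\one_S$ be the incidence vector of $S$. An instance specifies the constraint, a cost vector $c\ge0$ and a vector $a_i\geq 0$ for each player $i$. All of these are public and given explicitly. A player of type $t_i\geq 0$ has value $t_i\,a_i(S)$ for $S$. We only use integer types.

The welfare of $S$ is $\omega(S)$, where $\omega=\sum_i t_ia_i-c$ is the vector of \emph{net weights}. The optimal welfare is nonnegative in all our problems. An allocation rule $f$ is an \emph{$\alpha$-approximation} if $\omega(f(t))\ge\max_S\omega(S)/\alpha$ for every profile $t$. In particular, it obtains positive welfare whenever this is possible.

The rule $f$ is \emph{monotone} if $a_i(f(t))$ is nondecreasing in $t_i$, for every $i$ and $t_{-i}$. Adding the two incentive constraints between a pair of types shows that every incentive-compatible mechanism has a monotone allocation rule. This is the only property of mechanisms that we use. The next proposition illustrates how restrictive it is when there are costs.

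\begin{proposition}
Unless $\mathrm P=\mathrm{NP}$, there is no incentive-compatible FPTAS for linear players under a knapsack constraint.
\end{proposition}
\begin{proof}
Take a Subset Sum instance with positive integers $p=(p_1,\dots,p_m)$ and target $b>0$. A set $S$ is feasible if $p(S)\le b$. Let $a_0=p$, let $a_j=p+\frac12\one_j$ for $j\in[m]$, and let $c=mp+\frac14\one_{[m]}$. Let $f$ be a monotone $(1+\frac1m)$-approximation.

Suppose that $p(T)=b$. Set $t_0=m-|T|$, set $t_j=1$ for $j\in T$, and set the other types to $0$. The net weights are $\frac14$ on $T$ and $-\frac14$ elsewhere, so $f$ must choose $T$. Now raise the types one at a time to $(m,1,\dots,1)$. By monotonicity, each step decreases $p(f(t))$ by at most $\frac12$, and hence not at all. Thus $p(f(m,1,\dots,1))=b$ exactly when the Subset Sum instance has a solution.
\end{proof}

\section{Single-Parameter Mechanisms Compute Affine Maximizers}\label{sec-affine}

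Let $E$ be a set of $m$ projects, and let $\F\subseteq2^E$ contain the empty set and all singletons. Write $\OPT(v)=\max_{T\in\F}v(T)$. Let $\F^+$ be obtained from $\F$ by adding four exclusive projects $L^-,L^+,H^-,H^+$.

\begin{theorem}\label{thm-affine}
Let $\alpha,K$ be positive integers and let $0<\varepsilon<1$. There is an explicit instance over $\F^+$ with $m+8$ players, whose numbers have numerators and denominators at most $poly(m,\alpha,K,\frac1\varepsilon)$, with the following property. For every monotone $\alpha$-approximation $f$ there are offsets $\gamma:\F\to\mathbb R$ and an algorithm that maps each $v\in\{0,\dots,K\}^E$ to a set $A(v)\in\F$ such that:
\begin{enumerate}
\item $v(A(v))+\gamma(A(v))\ \ge\ \max_{T\in\F}\{v(T)+\gamma(T)\}-\varepsilon$.
\item $v(A(v))\ \ge\ \OPT(v)/\alpha-\varepsilon$.
\end{enumerate}
Given oracle access to $f$, the algorithm runs in deterministic time $poly(m,\log\frac{\alpha K}{\varepsilon})$.
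\end{theorem}

The theorem does not claim that $f$ itself is an affine maximizer. The offsets are used only in the analysis.

\subsection{The Instance}

Set
\begin{gather*}
h=35m,\qquad \mu=3mh^2,\qquad \Lambda=\lceil4m\mu/\varepsilon\rceil,\qquad M=\Lambda K+2\mu+1,\\
B=10\alpha(m+1)(M+1),\qquad \eta=\frac1{4B(m+8)^3},\qquad \theta=(m+1)\eta .
\end{gather*}
Arrange the exclusive projects in the cycle $L^+\to H^-\to H^+\to L^-\to L^+$. There are three kinds of players.
\begin{itemize}
\item Each $e\in E$ has an \emph{owner}. His vector is $1+\eta$ on $e$ and $\eta$ on the rest of $E$. On $L^-,L^+,H^-,H^+$ it is $0,\theta,1,1+\theta$, respectively.
\item Each exclusive project $x$ has a \emph{supporter}. His vector is $\eta$ on $E$, $1$ on $x$, $0$ on the predecessor of $x$ in the cycle, and $\theta$ on the other two exclusive projects.
\item Each exclusive project $x$ has an \emph{auditor}. His vector is $M+1$ on $E$, $1$ on $x$, and $1+\eta$ on the other three exclusive projects.
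\end{itemize}
Thus the owner of $e$ ranks the nonempty alternatives as follows:
\begin{equation}\label{eq-rank}
L^-\ \prec\ \{T\in\F: e\notin T\}\ \prec\ L^+\ \prec\ H^-\ \prec\ \{T\in\F:e\in T\}\ \prec\ H^+.
\end{equation}

Types lie in $\{0,\dots,2B\}$ and the cost is $c=B\sum_ia_i$, so $\omega=\sum_i(t_i-B)a_i$. The \emph{ideal weights} are the integers obtained from this formula by replacing $\eta$ and $\theta$ with $0$. The welfare of any alternative is within $m(m+8)B\theta\le\frac14$ of its ideal weight.

We use the following \emph{standard profiles}. Fix $w\in[M]^E$. The owner of $e$ has type $B+w_e$, and all auditors have type $B$. Each exclusive project is either \emph{inactive}, meaning that its supporter has type $0$, or \emph{active at level $u$}, meaning that its supporter's type is chosen to make its ideal weight $u$. Every integer level in $[-B/2,B/2]$ is available, and all levels used below are in this range. We write $\pf{w}{x{:}u,\ y{:}u'}$ for the profile in which exactly the listed projects are active.

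In a standard profile each $e\in E$ has ideal weight $w_e\geq 1$, and inactive projects have negative ideal weight. The outcome therefore has positive welfare. It is either an active project of nonnegative level or a nonempty member of $\F$. In the second case we call the profile \emph{ordinary}.

\subsection{Proof of Theorem \ref{thm-affine}}
\subsubsection{Moving between Exclusive Projects}

\begin{lemma}\label{lem-audit}
If $x$ and $y$ are active in a standard profile, at levels $u$ and $u'\ge u+2$, then the outcome is not $x$.
\end{lemma}
\begin{proof}
Suppose that it is, so $u\ge0$. Lower the type of the auditor of $x$ by $u+1$. The ideal weights of $x$ and of all projects in $E$ become negative, while that of $y$ stays positive. The new outcome has positive welfare, so it is an exclusive project other than $x$. The auditor strictly prefers it to $x$, contradicting monotonicity.
\end{proof}

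\begin{lemma}\label{lem-pass}
Let $x$ be the successor of $y$ in the cycle.
\begin{enumerate}
\item If $\pf w{y{:}u}$ is ordinary, or $\pf w{y{:}u,\ x{:}u'}$ is ordinary for some $u'\le u-2$, then $\pf w{y{:}u,\ x{:}u-2}$ is ordinary.
\item For every $u'$, if $\pf w{y{:}u,\ x{:}u'}$ is ordinary then so is $\pf w{x{:}u'}$.
\item If $\pf w{y{:}u}$ is ordinary and $u'<u$, then so is $\pf w{y{:}u'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In Part 1 we raise the type of the supporter of $x$. The new outcome is not $x$, by Lemma \ref{lem-audit}. It is not $y$, which he values less than every nonempty member of $\F$. In Parts 2 and 3 we lower the type of the supporter of $y$. The only remaining active project is $x$ or $y$, respectively, and he values both more than every member of $\F$.
\end{proof}

A \emph{pass} is an application of Part 1 followed by Part 2. It replaces an active project at level $u$ by its successor at level $u-2$, and keeps the profile ordinary.

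\subsubsection{The Threshold Function}

Let $W(w)$ be the largest level $u$ for which $\pf w{L^+{:}u}$ is ordinary. We have $W(w)\ge-1$, and the approximation guarantee gives $W(w)\le\alpha(mM+1)\le B/10$. By Lemma \ref{lem-pass}, $W(w)$ can be found by binary search, and the profile
$$\pf w{L^+{:}W(w),\ H^-{:}W(w)-2}$$
is ordinary. Let $T(w)\in\F$ be its outcome. The approximation guarantee gives
\begin{equation}\label{eq-approx}
w(T(w))\ge\OPT(w)/\alpha-\tfrac12 .
\end{equation}

\begin{lemma}\label{lem-axis}
Let $w$ and $w'=w+\Delta\one_e$ be in $[M]^E$, where $\Delta$ has either sign. Then $W(w')\ge W(w)+\Delta-8$ if $e\in T(w)$, and $W(w')\ge W(w)-8$ otherwise.
\end{lemma}
\begin{proof}
Let $u=W(w)$. Changing the type of the owner of $e$ by $\Delta$ shifts the levels of $H^\pm$ by $\Delta$ and leaves those of $L^\pm$ unchanged. In each case below, monotonicity and (\ref{eq-rank}) exclude every active project as the outcome after this change, so the profile remains ordinary.

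\emph{Case I: $e\in T(w)$ and $\Delta>0$.} Make the change in the profile that defines $T(w)$. We reach $\pf{w'}{L^+{:}u,\ H^-{:}u+\Delta-2}$. Deactivate $L^+$ by Part 2 of Lemma \ref{lem-pass}. Three passes lead to $\pf{w'}{L^+{:}u+\Delta-8}$.

\emph{Case II: $e\notin T(w)$ and $\Delta<0$.} Again make the change in the profile that defines $T(w)$. The level of $H^-$ is now below $u-2$, so a pass is possible. Four passes lead to $\pf{w'}{L^+{:}u-8}$.

\emph{Case III: $e\in T(w)$ and $\Delta<0$.} From $\pf w{L^+{:}u}$, two passes lead to $\pf w{H^+{:}u-4}$. Make the change there. Two more passes lead to $\pf{w'}{L^+{:}u+\Delta-8}$.

\emph{Case IV: $e\notin T(w)$ and $\Delta>0$.} From $\pf w{L^+{:}u}$, three passes lead to $\pf w{L^-{:}u-6}$. Make the change there. One more pass leads to $\pf{w'}{L^+{:}u-8}$.
\end{proof}

Applying the lemma at both endpoints gives, for $\Delta\ge0$,
\begin{equation}\label{eq-lip}
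-8\le W(w+\Delta\one_e)-W(w)\le\Delta+8 .
\end{equation}

\subsubsection{From One Coordinate to All Coordinates}

Lemma \ref{lem-axis} says that $\one_{T(w)}$ is an approximate subgradient of $W$ along each axis. We now show that if this holds in one more direction, then it holds in all directions. For $T\in\F$ let $V_T(y)=W(y)-y(T)$, and let $\sigma^T$ be the vector that is $1$ on $T$ and $-1$ elsewhere.

\begin{lemma}\label{lem-global}
Let $z\in\{h+1,\dots,M-h\}^E$ and $T=T(z)$. If $V_T(z-h\sigma^T)\le V_T(z)+10m$, then $V_T(y)\ge V_T(z)-16m$ for every $y\in[M]^E$.
\end{lemma}
\begin{proof}
Write $V=V_T$ and $\sigma=\sigma^T$. Say that $y\succeq y'$ if $\sigma_ey_e\ge\sigma_ey'_e$ for all $e$. By (\ref{eq-lip}), $y\succeq y'$ implies $V(y)\le V(y')+8m$. Every point has a common upper bound with $z$ in this order. It therefore suffices to prove that $V(y)\ge V(z)-8m$ for $y\succeq z$.

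Move from $z$ to $y$ one coordinate at a time. We show by induction that each step decreases $V$ by at most $8$. Let $x$ be the current point, so $V(x)\ge V(z)-8m$, and let $e$ be the next coordinate. Since $x_e=z_e$, the point $x'=x-h\sigma_e\one_e$ is in $[M]^E$. It satisfies $x'\succeq z-h\sigma$, and hence
$$V(x')\le V(z)+18m\le V(x)+26m .$$
If $T(x)$ and $T$ disagreed on $e$, Lemma \ref{lem-axis} would give $V(x')\ge V(x)+h-8>V(x)+26m$. So they agree on $e$. By the same lemma, the step decreases $V$ by at most $8$.
\end{proof}

\subsubsection{The Algorithm}

Given $v$, let $w=(\mu+1)\one_E+\Lambda v$ and define
$$\Psi(z)=W(z)-\|z-w\|_2^2/h^2 .$$
The \emph{neighbors} of $z$ are the points $z\pm h\one_e$ for $e\in E$, and the point $z-h\sigma^{T(z)}$. Start at $z=w$, and move to a neighbor with a larger value of $\Psi$ as long as there is one. Output $A(v)=T(z)$ for the final point $z$.

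\paragraph{Running Time.} Let $z$ be a visited point and let $D=\|z-w\|_1$. Since $\Psi(z)\ge\Psi(w)$, inequality (\ref{eq-lip}) gives
$$D^2/(mh^2)\le W(z)-W(w)\le D+8m .$$
Thus $D\le2mh^2$, and all coordinates of $z$ are in $\{h+1,\dots,M-h\}$. Each move increases $\Psi$ by at least $1/h^2$, and the total increase is at most $2mh^2+8m$. So there are $O(m^5)$ moves, each using $O(m\log B)$ calls to $f$.

\paragraph{Affine Maximization.} Let $z$ be the final point, $T=T(z)$ and $g=2(z-w)/h^2$. Every neighbor $z+y$ satisfies
$$W(z+y)-W(z)\le g\cdot y+\|y\|_2^2/h^2 .$$
Taking $y=\pm h\one_e$ and using Lemma \ref{lem-axis}, we get $h|g_e-\one_T(e)|\le9$. Taking $y=-h\sigma^T$ then gives $V_T(z+y)-V_T(z)\le(g-\one_T)\cdot y+m\le10m$. Hence Lemma \ref{lem-global} applies.

For $S\in\F$ define $\gamma_0(S)=\min_{y\in[M]^E}V_S(y)$. This does not depend on $v$, and $w(S)+\gamma_0(S)\le W(w)$ for every $S$. On the other hand, since $W(z)\ge W(w)$,
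$$w(T)+\gamma_0(T)\ge w(T)+V_T(z)-16m\ge W(w)-D-16m\ge W(w)-\mu .$$
Part 1 follows with $\gamma(S)=\big(\gamma_0(S)+(\mu+1)|S|\big)/\Lambda$.

\paragraph{The Approximation Guarantee.} By (\ref{eq-approx}) applied at $z$,
$$w(T)\ge\OPT(w)/\alpha-2D-\tfrac12\ge\Lambda\,\OPT(v)/\alpha-2\mu .$$
Also $w(T)\le\Lambda v(T)+m(\mu+1)$. Since $2\mu+m(\mu+1)\le\varepsilon\Lambda$, Part 2 follows. \qed

\section{Algorithms Beat Mechanisms in Interval Scheduling}\label{sec-intervals}

\begin{theorem}\label{thm-intervals}
Let $k\ge1$ and $0<\beta<\frac k{k+48}$. If there is a polynomial-time incentive-compatible $q^\beta$-approximation for $3k$-interval scheduling with linear players, then $\collapse$.
\end{theorem}

We identify a tuple $z\in[N]^d$ with the set of vertices $\{(j,z_j):j\in[d]\}$. A \emph{matching} is a set of pairwise disjoint tuples. We first describe one instance of three-dimensional matching that encodes every graph on $n$ vertices.

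Let $\Gamma$ be the following graph. For each $i\in[n]$ it has a path with nodes $(i,1),\dots,(i,2n-1)$, whose edges are colored $1$ and $2$ alternately. For each pair $i\ne j$ it has a \emph{cross edge} of color $3$ between $(i,2j-1)$ and $(j,2i-1)$. Edges that meet have different colors.

Define a system of triples $Q_n$ as follows, with coordinates taken modulo $3$. Each node of $\Gamma$ gets a triple of three new vertices. Each edge of color $\kappa$ gets three new vertices $y,z,z'$ and two triples. Read in coordinates $\kappa,\kappa+1,\kappa+2$, these are $(x,y,z)$ and $(x',y,z')$, where $x$ and $x'$ are the $\kappa$'th vertices of the triples of its endpoints. In total there are at most $7n^2$ triples.

For a graph $G$ on $[n]$, let $\Gamma_G$ be obtained from $\Gamma$ by deleting the cross edges of pairs that are not adjacent in $G$. Let $Q_G\subseteq Q_n$ consist of the triples of its nodes and edges. An independent set has $n$ nodes on a path only if it takes all the odd nodes, and the $n-1$ even nodes meet no cross edge. So the independence numbers satisfy $\mathrm{ind}(\Gamma_G)=n(n-1)+\mathrm{ind}(G)$. The intersection graph of $Q_G$ is $\Gamma_G$ with every edge subdivided twice, and each such subdivision adds one to the independence number \cite{Pol}. Hence the largest matching in $Q_G$ has size
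\begin{equation}\label{eq-gadget}
|E(\Gamma_G)|+n(n-1)+\mathrm{ind}(G).
\end{equation}

\begin{lemma}\label{lem-embed}
There is a constant $C_0$ such that the following holds for all $N\geq 2$ and $0<\rho\le1$. Let $\Rg$ be a downward-closed family of matchings in $[N]^3$ whose members of size $s$ have at least $(2\rho N^3)^s$ orderings in total. If $s\ge C_0n^{20}\rho^{-48}\log N$, then $[N]^3$ contains a copy of $Q_n$ all of whose matchings are in $\Rg$.
\end{lemma}

We prove the lemma in Subsection \ref{subsec-embed} and derive the theorem in Subsection \ref{subsec-intervals}.

\subsection{Proof of Lemma \ref{lem-embed}}\label{subsec-embed}

We use the following container theorem. A set is independent in a hypergraph if it contains no edge.

\begin{theorem}[Campos and Samotij {\cite[Theorem A]{CS}}]\label{thm-containers}
Let $\mathcal H$ be an $r$-uniform hypergraph on a finite set $U$, and let $0<p\le1/(8r^2)$. There is a family of subsets of $U$, called containers, indexed by subsets of $U$ of size at most $8r^2p|U|$, such that:
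\begin{enumerate}
\item Every independent set lies in a container.
\item For each container $C$ there is a family $\mathcal G$ of subsets of $C$, each of size at least two, such that $\sum_{g\in\mathcal G}p^{|g|}\le p|U|$ and every edge of $\mathcal H$ inside $C$ contains a member of $\mathcal G$.
\end{enumerate}
\end{theorem}

\paragraph{A Dense Container.} Let $r=7n^2$ and $U=[N]^3$. Let the edges of $\mathcal H$ be the matchings of size $r$ that are not in $\Rg$, so all members of $\Rg$ are independent. Choose $p$ so that $pN^3=s/(8r^2\log_2(N^3+1))$. There are at most $2^s$ containers, so by counting orderings, one of them has size $|C|\ge\rho N^3$. Let $\mathcal G$ be its family. We may discard all members of $\mathcal G$ that are not matchings.

Let $Q^+$ be $Q_n$ together with $r$ isolated triples. It has at most $2r$ triples and $6r$ vertices. It suffices to find a copy of $Q^+$ inside $C$ that contains no member of $\mathcal G$. Indeed, every matching in the resulting copy of $Q_n$ extends by isolated triples to a matching of size $r$. This matching is not an edge of $\mathcal H$, and so it is in $\Rg$.

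\paragraph{A Distribution on Triples.} This step uses dependent random choice \cite{FS}. Expectations are over uniform choices. Let $\lambda_\kappa(x,y)$ be the fraction of $z\in[N]$ for which $(x,y,z)$, read in coordinates $\kappa,\kappa+1,\kappa+2$, is in $C$. Let
$$\psi_\kappa(x,x')=\Ex_y\,\lambda_\kappa(x,y)\lambda_\kappa(x',y).$$
This is the fraction of choices of $y,z,z'$ that put both triples of an edge in $C$. Set $\zeta=\frac\rho2(\frac\rho6)^3$ and $\tau=\zeta^2/(8r)$. Call a pair of triples $e,e'$ \emph{bad} if $\psi_\kappa(e_\kappa,e'_\kappa)<\tau$ for some $\kappa$.

Let $C'$ consist of the triples $e\in C$ with $\Ex_y\lambda_\kappa(e_\kappa,y)\ge\rho/6$ for all $\kappa$. Each $\kappa$ excludes at most $\rho N^3/6$ triples, so $|C'|\ge\rho N^3/2$. For independent uniform $y_1,y_2,y_3\in[N]$, put
$$\nu(e)=\one_{C'}(e)\prod_\kappa\lambda_\kappa(e_\kappa,y_\kappa),\qquad Z=\Ex_e\,\nu(e),\qquad Y=\Ex_{e,e'}\,\nu(e)\nu(e')\one[e,e'\text{ is bad}].$$
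The expectation of $Z$ is at least $\zeta$. The expectation of $\nu(e)\nu(e')$ is at most $\prod_\kappa\psi_\kappa(e_\kappa,e'_\kappa)$, so that of $Y$ is at most $\tau$. We can therefore fix $y_1,y_2,y_3$ with $Z^2-4rY\ge\zeta^2/2$. In particular $Z\ge\tau$. Under the distribution proportional to $\nu$, every triple has probability at most $1/(\tau N^3)$, and two independent samples are bad with probability $Y/Z^2\le1/(4r)$.

\paragraph{A Random Embedding.} Map the node triples and the isolated triples of $Q^+$ to independent samples from this distribution. With probability at least $\frac34$, no edge of $\Gamma$ has a bad pair of endpoints. Then, independently for each edge, choose $y,z,z'$ uniformly among the choices that put its two triples in $C$. If its endpoints are bad, choose among all $N^3$ possibilities instead.

The vertices are thus chosen in blocks of three. Given the previous blocks, each value of a block has probability at most $1/(\tau N^3)$. Consequently, any $j$ distinct vertices take $j$ prescribed values with probability at most $(\tau N)^{-j}$. In particular, the map fails to be injective with probability at most $18r^2/(\tau^2N)$.

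If a matching $g$ lies in the image, it is the image of $|g|$ disjoint triples of $Q^+$. This has probability at most $\pi^{|g|}$, where $\pi=2r/(\tau N)^3$. For large $C_0$ we have $\pi\le p$. Since the members of $\mathcal G$ have size at least two, the probability that one of them lies in the image is at most
$$\sum_{g\in\mathcal G}\pi^{|g|}\le\Big(\frac\pi p\Big)^2pN^3=\frac{32r^4\log_2(N^3+1)}{\tau^6s}=O\Big(\frac{n^{20}\log N}{\rho^{48}s}\Big).$$
Since $s\le N$, both failure probabilities are below $\frac14$ for large $C_0$. So the required copy exists. \qed

\subsection{Proof of Theorem \ref{thm-intervals}}\label{subsec-intervals}

\paragraph{The Instance.} Let $d=3k$ and $E=[N]^d$, and let $\F$ be the family of matchings. Use the $q=dN$ vertices as time slots. A project in $E$ occupies its $d$ vertices, and each of the four exclusive projects occupies all slots. The feasible sets are exactly $\F^+$. Apply Theorem \ref{thm-affine} with $\alpha=\lceil q^\beta\rceil$, $K=N+2$ and $\varepsilon=\frac14$. We obtain an algorithm $A$ that runs in time $poly(N)$. Shift the offsets so that $\max\gamma=0$.

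\paragraph{The Range.} Let $\Rg$ consist of all subsets of matchings $T$ with $\gamma(T)\ge-N-1$. For any $P\subseteq E$, the set $T'=A(K\one_P)$ satisfies
\begin{equation}\label{eq-dominate}
|T'\cap P|\ge|T\cap P|\qquad\text{for all }T\in\Rg,
\end{equation}
because Part 1 of Theorem \ref{thm-affine} gives $K|T'\cap P|\ge K|T\cap P|-N-\frac54$.

Let $s=\lfloor N/\alpha\rfloor$ and let $S$ be a perfect matching. Part 1 shows that $A(\one_S)\in\Rg$, and Part 2 shows that $|A(\one_S)\cap S|\ge s$. So every perfect matching contains a member of $\Rg$ of size $s$. By symmetry, $\Rg$ contains a fraction at least $\binom Ns^{-1}\ge(s/(eN))^s$ of all matchings of size $s$. There are $(N!/(N-s)!)^d\ge(N/e)^{sd}$ ordered matchings of this size.

Split the coordinates into $k$ groups of three. An ordered matching is determined by its projections to the groups. For some group, therefore, the projection $\Rg'$ of $\Rg$ has at least
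$$(N/e)^{3s}(s/(eN))^{s/k}\ge(2\rho N^3)^s,\qquad\text{where }\rho=\frac{(s/N)^{1/k}}{2e^4},$$
ordered members of size $s$. The family $\Rg'$ is downward closed and consists of matchings.

\paragraph{The Reduction.} We have $s\rho^{48}=\Omega(N^{1-\beta-48\beta/k})$, and the exponent is positive. Thus for some $N=poly(n)$, Lemma \ref{lem-embed} gives a copy of $Q_n$ all of whose matchings are in $\Rg'$. The group and the copy are the advice.

Given a graph $G$ on $[n]$, let $P$ be the set of projects whose projection is in the copy of $Q_G$, and compute $T'=A(K\one_P)$. The set $T'\cap P$ projects injectively to a matching in $Q_G$. By (\ref{eq-dominate}), this matching is a largest one. By (\ref{eq-gadget}), its size reveals $\mathrm{ind}(G)$. \qed

\section{A Separation without Costs}\label{sec-nocost}

Recall that in $d$-packing with a choice of site, an alternative consists of one site and a set of that site's projects with disjoint resources. Each player's vector has an entry for each site and each project.

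\begin{theorem}\label{thm-nocost}
There is a constant $c_0>0$ such that, for every sufficiently large $d$, a polynomial-time incentive-compatible $2^{c_0\sqrt d}$-approximation for $d$-packing with a choice of site implies $\collapse$. This holds even with no costs and with types in $\{0,1\}$.
\end{theorem}

The proof has two parts. First, we use competition among the sites to find one site where adding demand rarely causes the site to lose. Second, we show that deciding whether this site wins solves the problem in the next lemma, which is proved in Subsection \ref{subsec-lists}. Here two tuples are \emph{disjoint} if they have no entry in common.

\begin{lemma}\label{lem-lists}
There are constants $\Delta\in\mathbb N$ and $0<\delta,\kappa<1$, and a promise problem that has polynomial-size circuits only if $\collapse$, with the following property. Let $s\ge n/\delta$, $N\ge6\Delta s$ and $Z=[N]^\Delta$. Let $\mathcal U\subseteq Z^s$ have density at least $2^{-\delta s}$, and suppose that each of its members has $\Delta s$ distinct entries. Then a circuit of size $poly(N)$ maps instances of size $n$ to lists $Z_1,\dots,Z_s\subseteq Z$ such that:
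\begin{enumerate}
\item For a yes-instance, $Z_1\times\dots\times Z_s$ intersects $\mathcal U$.
\item For a no-instance, at most $(1-\kappa)s$ of the lists can be given pairwise disjoint representatives.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorem \ref{thm-nocost}}
\subsubsection{The Instance}

Fix an integer $\alpha\ge2$. Let $L=O(\log\alpha)$ satisfy $(1-\kappa)^L<1/(4\alpha^2)$. Set $D=\log_2(8e\alpha^2)$, $b=\lceil D/\delta\rceil$ and $\ell=bL$. We rule out ratio $\alpha$ whenever $d\ge1+\ell\Delta$. Since $\ell=O(\log^2\alpha)$, this proves the theorem.

Let $K=4\alpha^2\lceil n/\delta\rceil$, $N=6\ell\Delta^2K^2$, $Z=[N]^\Delta$ and $E=[K]\times Z^\ell$. The project $(i,z_1,\dots,z_\ell)$ needs a resource $i$, called its \emph{row}, and a resource $(j,x)$ for every entry $x$ of every $z_j$. There are sites $0,1,\dots,R$, where $R=400\ell K|E|$. Site $0$ has no projects, and every other site has its own copy of $E$.

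One player, whose type we fix to $1$, values site $0$ at $K/(2\alpha)$ and nothing else. For each site $g\ge1$ and each $e\in E$ there is a player $(g,e)$. His vector is $1$ on the copy of $e$ at $g$ and $0$ on the other projects. It is $(R+2)\eta$ on site $0$, $(R+1)\eta$ on site $g$, and $h\eta$ on every other site $h$. Here $\eta=1/(2R|E|(R+2))$, so these small values contribute at most $1$ to the welfare. The instance has size $poly(n)$.

Let $f$ be a monotone $\alpha$-approximation. Monotonicity gives:
\begin{itemize}
\item[$(*)$] If the chosen site is not in $\{0,g\}$ and we lower the types of some players of site $g$, then the chosen site stays outside $\{0,g\}$ and its index does not increase.
\end{itemize}

A \emph{background} is a profile at which site $0$ is chosen. For example, we obtain one by giving type $0$ to all players $(g,e)$. A site $g\geq 1$ is \emph{fresh} if all its players have type $0$. To \emph{add $P\subseteq E$ at $g$} is to give type $1$ to the players $(g,e)$ with $e\in P$. For a background and a fresh site $g$, let $Y_g$ be the family of sets whose addition at $g$ causes $g$ to be chosen. Let $F_g$ consist of the packings in $Y_g$. By $(*)$, adding a set that is not in $Y_g$ gives another background.

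\begin{lemma}\label{lem-sites}
Fix a background and distinct fresh sites $g,h$.
\begin{enumerate}
\item Every packing of size $K$ is in $F_g$, and every member of $F_g$ has size at least $K/(4\alpha^2)$.
\item Every member of $Y_g$ contains a member of $F_g$.
\item Adding $P\notin Y_h$ at $h$ can only remove sets from $Y_g$.
\item Let $T\in F_h$, $T\subseteq P\notin Y_h$, and let $T'\in F_g$, $T'\subseteq P'\notin Y_g$. Then adding $P$ at $h$ removes $T'$ from $F_g$, or adding $P'$ at $g$ removes $T$ from $F_h$.
\end{enumerate}
\end{lemma}
\begin{proof}
Site $0$ has welfare between $K/(2\alpha)$ and $K/(2\alpha)+1<K/\alpha$. So it is not chosen when a packing of size $K$ is added, and $T\in F_g$ implies $|T|+1\ge K/(2\alpha^2)$. This proves Part 1.

If $P\in Y_g$ is not a packing, some $e\in P$ is not built. Player $(g,e)$ strictly prefers site $0$ to this outcome, so lowering his type cannot cause site $0$ to be chosen. Hence $P\setminus\{e\}\in Y_g$, and Part 2 follows by repetition.

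Suppose that $g$ is chosen when $P$ is added at $h$ and $S$ is added at $g$. Remove $P$. By $(*)$ the chosen site is not $0$, so $S\in Y_g$. This proves Part 3.

For Part 4, suppose that $T'$ is not removed. With $T'$ added at $g$, site $g$ is chosen both when $P$ is added at $h$ and when nothing is. By $(*)$, it is also chosen when the intermediate set $T$ is added at $h$. If $T$ is not removed either, then by symmetry $h$ is chosen at this same profile, a contradiction.
\end{proof}

\subsubsection{Finding a Good Site}

Call $T\in F_g$ \emph{robust} if all its supersets are in $Y_g$, and \emph{fragile} otherwise. Let $X$ be a uniformly random $K\times\ell$ matrix over $Z$. A set of projects is \emph{$j$-consistent} with $X$ if each of its projects $(i,z_1,\dots,z_\ell)$ satisfies $(z_1,\dots,z_j)=(X_{i1},\dots,X_{ij})$. For $0\le j\le\ell$ and $s\in[K]$, let $F_g(X,j,s)$ be the set of members of $F_g$ of size $s$ that are $j$-consistent with $X$. Call $(g,X,j,s)$ \emph{bad} if this set is nonempty and all its members are fragile.

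\begin{lemma}\label{lem-good}
There are a background and a fresh site $g$ such that, with probability at least $\frac34$ over $X$, no $(g,X,j,s)$ is bad.
\end{lemma}
\begin{proof}
We use a tournament argument in the spirit of Ko \cite{Ko}. Suppose that the lemma is false, and consider the potential
$$\Phi=\sum_{g\text{ fresh}}\ \sum_{j,s}\Ex_X\ln\big(1+|F_g(X,j,s)|\big)\ \le\ 4R\ell K|E| .$$
Take a background with at least $R/2$ fresh sites. Let each bad tuple $(g,X,j,s)$ spread mass $\Pr[X]$ evenly over the pairs $(g,T)$ with $T\in F_g(X,j,s)$. The total mass is at least $R/8$.

For each fragile pair $(h,T)$ fix a set $P\supseteq T$ outside $Y_h$. Say that $(h,T)$ \emph{eliminates} $(g,T')$ if $g=h$, or if adding $P$ at $h$ removes $T'$ from $F_g$. By Lemma \ref{lem-sites}, of any two fragile pairs one eliminates the other. By averaging, some pair eliminates at least half of the mass. Add its set $P$ to the background.

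No term of $\Phi$ increases. Removing a fraction $x$ of a nonempty set $F$ decreases $\ln(1+|F|)$ by at least $x/2$, so $\Phi$ decreases by at least $R/32$. Starting with all sites fresh, we can repeat this step $R/2$ times. The total decrease is at least $R^2/64>4R\ell K|E|$, a contradiction.
\end{proof}

\subsubsection{The Reduction}

Fix the background and the site of Lemma \ref{lem-good}. With probability at least $\frac12$, no tuple is bad and the $\Delta K$ numbers in each column of $X$ are distinct. The rows of such a matrix form a packing of size $K$. Let $s_j$ be the smallest size of a member of $F_g$ that is $j$-consistent with $X$. By Lemma \ref{lem-sites},
$$K/(4\alpha^2)\le s_0\le s_1\le\dots\le s_\ell\le K .$$
By the choice of $L$, some $j\in\{b,2b,\dots,Lb\}$ has $s_{j-b}>(1-\kappa)s_j$. Let $s=s_j$, and let $I$ be the set of rows of a robust member of $F_g(X,j,s)$.

Fix a value of $(j,s,I)$ that is obtained with probability at least $\big(2LK\binom Ks\big)^{-1}$. For large $n$ this is at least $2^{-Ds}$, since $\binom Ks\le(4e\alpha^2)^s$. Let $\mathcal X$ be the set of matrices that give this value. Let $p_i$ be the density of the restriction of $\mathcal X$ to the rows $I$ and the first $i$ columns. We have $p_j\ge2^{-Ds}$ and $p_{j-b}\le1$, so $p_i/p_{i-1}\ge2^{-\delta s}$ for some $j-b<i\le j$. Hence there is a restriction $X^*$ to the rows $I$ and the first $i-1$ columns whose set $\mathcal U\subseteq Z^I$ of possible $i$'th columns has density at least $2^{-\delta s}$.

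Apply Lemma \ref{lem-lists} to $\mathcal U$. Given the lists $(Z_r)_{r\in I}$, let $P$ contain every project $(r,z_1,\dots,z_\ell)$ with $r\in I$ such that $z_1,\dots,z_{i-1}$ agree with row $r$ of $X^*$ and $z_i\in Z_r$. The remaining coordinates are arbitrary.

For a yes-instance, some $X\in\mathcal X$ extends $X^*$ and satisfies $X_{ri}\in Z_r$ for all $r\in I$. Its robust packing is contained in $P$, so $P\in Y_g$.

Conversely, if $P\in Y_g$ then $P$ contains some $T\in F_g$. This packing is $(j-b)$-consistent with every $X\in\mathcal X$ that extends $X^*$, so $|T|>(1-\kappa)s$. The tuples $z_i$ of its projects are disjoint representatives of $|T|$ different lists, so the instance is not a no-instance.

With the fixed objects as advice, one call to $f$ thus solves the promise problem. \qed

\subsection{Proof of Lemma \ref{lem-lists}}\label{subsec-lists}

The \emph{factor graph} of a 3CNF formula specifies the variable in each position of each clause, but not its sign. Feige and Jozeph \cite{FJ} give a constant $\varepsilon_0>0$ and a fixed family of factor graphs with the following property. Unless $\collapse$, no polynomial-size circuits, given the signs, distinguish satisfiable formulas from those in which every assignment violates an $\varepsilon_0$ fraction of the clauses. The occurrence reduction of \cite{PY} depends only on the factor graph. So, after decreasing $\varepsilon_0$, we may assume that each variable occurs at most $\Delta_0=O(1)$ times. This is our promise problem, and $n$ is the number of clauses.

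\paragraph{The Options.} Choose a constant $t$ with $3\cdot2^{-t}+(3/4)^t\le\varepsilon_0/4$, and let $\Delta=\Delta_0t^3$. Create $t$ \emph{slots} for each variable. For each clause create $t^4$ slots, $t$ for each way of attaching its three positions to slots of their variables. If $\delta$ is small, there are at most $s$ slots. By first taking disjoint copies of the formula, we can also arrange that there are $m_0=\Theta(s)$ clauses. Add dummy slots to reach exactly $s$.

For each clause slot $C$, position $p$ and bit $a$, there is a resource $(C,p,a)$. A variable slot has an option for each bit $a$, which uses $(C,p,1-a)$ for all positions $(C,p)$ attached to it. A clause slot $C$ has an option for each pair $(p,a)$, which uses $(C,p,a)$. A dummy slot has one option. Pad every option with private resources to an ordered $\Delta$-tuple. There are at most $6\Delta s\le N$ resources.

Consider a string $\xi$ with one bit for each variable slot and two bits for each clause slot. The two bits encode a position, by a fixed map onto $\{1,2,3\}$. The string selects an option in every slot. A variable slot uses its bit. A clause slot uses its position and the bit of the variable slot attached there. The selected options are always pairwise disjoint.

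\paragraph{A Shattered Set.} Under a random injection of the resources into $[N]$, the options selected by any fixed $\xi$ form a uniformly random member of $Z^s$ with distinct entries. We can therefore fix an injection for which the set $\Xi$ of strings that select a member of $\mathcal U$ has density at least $2^{-\delta s}$. A set of bit positions is \emph{shattered} if every assignment to it extends to a string in $\Xi$. Pajor's lemma \cite{Paj} states that at least $|\Xi|$ sets are shattered. So a uniformly random set $J$ of bit positions is shattered with probability at least $2^{-\delta s}$.

Given $J$, the \emph{designated} slot of a variable is its first slot whose bit is in $J$, if there is one. The designated slot of a clause is its first slot that is attached to three designated slots and has both bits in $J$, if there is one. A clause has no designated slot with probability at most $\varepsilon_0/4$. Each of the at most $2s$ bit positions affects at most $\Delta_0$ clauses. By the bounded differences inequality, the probability that more than $\varepsilon_0m_0/2$ clauses have no designated slot is $2^{-\Omega(s)}$. For small enough $\delta$ we can thus fix a shattered set $J$ for which this does not happen. None of these choices depends on the signs.

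\paragraph{The Lists.} Given the signs, the list of a designated clause slot consists of the options $(p,a)$ for which the value $a$ satisfies the literal in position $p$. Every other list contains all options of its slot.

Suppose that the formula is satisfiable. Set the bits of the designated variable slots according to a satisfying assignment, and let each designated clause slot encode a satisfied position. Since $J$ is shattered, this extends to a string in $\Xi$. All options that it selects are in the lists, proving Part 1.

Now take a no-instance, and suppose that all but $x$ lists have disjoint representatives. Assign each variable according to the representative of its designated slot, or arbitrarily if there is none. A clause with a designated slot is satisfied, unless that slot or a slot attached to it has no representative. At most $\varepsilon_0m_0/2+\Delta_0x$ clauses are therefore violated. Hence $x\ge\varepsilon_0m_0/(2\Delta_0)\ge\kappa s$ for a suitable constant $\kappa$, proving Part 2. \qed

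\end{document}
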